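\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{lmodern,mathtools,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RRnn}{\mathbb R_{\ge0}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ch}{ch}
\numberwithin{equation}{section}

\title{From random independent sets to list colorings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that maximum-degree bounds on the fractional chromatic number of a hereditary class of graphs, of order $\Delta/(\log\Delta)^p$ for any $p\ge0$, hold for the list chromatic number with the same leading constant.
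No assumption is made on the number of vertices or on the correlations of the random independent sets involved.
This follows from a rounding theorem with a power-saving error, which turns the local Shearer bound into Molloy's theorem and Edmonds's matching polytope theorem into Kahn's theorem on list edge colorings of multigraphs.
We deduce that Molloy's bound for list coloring triangle-free graphs is asymptotically sharp if and only if Shearer's bound on their independence number is.
\end{abstract}

\maketitle

\section{Introduction}

Let $G=(V,E)$ be a finite simple graph with maximum degree $\Delta(G)$ and independence number $\alpha(G)$, and write $N(v)$ and $N[v]$ for the open and closed neighborhoods of $v$.
The fractional chromatic number $\chi_f(G)$ is the least $k$ for which some random independent set contains every vertex with probability $1/k$.
The list chromatic number $\ch(G)$ is the least $k$ such that $G$ can be properly colored from any assignment of lists of size $k$.
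Thus
\begin{equation}\label{eq:chain}
 |V|/\alpha(G)\le\chi_f(G)\le\chi(G)\le\ch(G).
\end{equation}
For a function $w$ on $V$ we set $w(S)=\sum_{v\in S}w(v)$. Logarithms are natural unless a base is shown.

Bounds for the different terms of~\eqref{eq:chain} in locally sparse graphs have usually needed different proofs.
For triangle-free graphs of maximum degree $\Delta$, Shearer~\cite{She83} sharpened a theorem of Ajtai, Koml\'os and Szemer\'edi~\cite{AKS80} to show that the first term is at most $(1+o(1))\Delta/\log\Delta$.
Johansson~\cite{Joh96} obtained the same order for the last term, and Molloy~\cite{Mol19} obtained the same constant.
The order $\Delta/\log\Delta$ for $K_r$-free graphs was also established in two separate works~\cite{OAIa,OAIb}.
The second term can often be bounded by a short weighted induction, introduced by Martinsson and Steiner~\cite{MS25} and developed by Davies~\cite{Dav26} and by Davies, Dhawan, Methuku, Nguyen and Seo~\cite{DDMNS26}.
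The marginals obtained in~\cite{MS25,Dav26} asymptotically match list coloring bounds proved by local occupancy~\cite{DKPS20}.

We show that this agreement is a general phenomenon, unrelated to local sparsity.
One would like to build a coloring by repeatedly sampling independent sets, as in the R\"odl nibble~\cite{Rod85}.
When $|V|$ is small enough, a union bound shows that all degrees drop at the expected rate.
For larger graphs the usual substitute is the local lemma, but an arbitrary fractional coloring can correlate all the vertices of the graph.
Our main contribution is a nibble that tolerates such correlations.

\subsection{List coloring from fractional coloring}

A class of graphs is hereditary if it is closed under taking induced subgraphs.

\begin{theorem}\label{thm:hereditary}
Fix $A,p\ge0$ and a hereditary class $\cG$.
Suppose that every $G\in\cG$ of maximum degree at most $\Delta$ satisfies $\chi_f(G)\le(A+o(1))\Delta/(\log\Delta)^p$ as $\Delta\to\infty$.
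Then every such $G$ satisfies
\[
 \ch(G)\le(A+o(1))\frac{\Delta}{(\log\Delta)^p}.
\]
\end{theorem}

The hypothesis has to cover induced subgraphs: the join of $m$ five-cycles has maximum degree $5m-3$, fractional chromatic number $5m/2$ and chromatic number $3m$.

The precise statement concerns a single graph, and allows other local statistics in place of the degree.
A nonempty finite family $\cB$ of functions $b:V\to[0,1]$ is \emph{$(\Delta,K)$-local} if each $b\in\cB$ is supported on at most $\Delta$ vertices and each vertex lies in at most $\Delta^K$ of the supports.
For $U\subseteq V$ we write
\[
 \|U\|=\max_{b\in\cB}b(U).
\]

\begin{theorem}\label{thm:main}
For every $K\ge1$ there is a constant $C$ such that the following holds for all $\Delta\ge3$, $a\ge1$ and $0\le\theta\le K$.
Let $G=(V,E)$ have maximum degree at most $\Delta$, and let $\cB$ be $(\Delta,K)$-local.
If $\chi_f(G[U])\le\theta\|U\|+a$ for every $U\subseteq V$, then
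\[
 \ch(G)\le\theta\|V\|+C\Delta\left(\frac{a\log\Delta}{\Delta}\right)^{1/300}.
\]
\end{theorem}

The basic example is $\cB=\{\one_{N(v)}:v\in V\}$.
In this case the hypothesis holds whenever $\chi_f(H)\le\theta\Delta(H)+a$ for all induced subgraphs $H$, and the main term of the conclusion is $\theta\Delta(G)$.
We have not optimized the exponent.

\subsection{The constants of Shearer and Molloy}

Random regular graphs show that the bounds of Shearer and Molloy cannot be improved by more than a factor of two~\cite{Bol81}.
Whether either can be improved by any constant factor is a central open problem.
A better constant in Molloy's theorem gives one in Shearer's by~\eqref{eq:chain}.
We prove the converse.

\begin{theorem}\label{thm:triangle}
Fix $0<\zeta\le1/2$ and a hereditary class $\cG$ of triangle-free graphs.
Suppose that every nonempty $G=(V,E)\in\cG$ of maximum degree at most $\Delta$ satisfies $|V|/\alpha(G)\le(1-\zeta+o(1))\Delta/\log\Delta$ as $\Delta\to\infty$.
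Then every such $G$ satisfies
\[
 \ch(G)\le\bigl(1-(\zeta/32)^{10}+o(1)\bigr)\frac{\Delta}{\log\Delta}.
\]
In particular, the leading constant in Molloy's theorem is optimal if and only if the leading constant in Shearer's theorem is optimal.
\end{theorem}

We do not determine either optimal constant.
Theorem~\ref{thm:hereditary} shows that the optimal constants for the last three terms of~\eqref{eq:chain} are equal, and we leave open whether the constant for the first term equals them too.

\subsection{Applications}

Theorem~\ref{thm:hereditary} derives Molloy's theorem from~\cite{MS25}.
It similarly turns~\cite[Thms.~1 and~3]{Dav26}, with constant weights, into list coloring bounds with the leading constants found in~\cite{DKPS20}.
From the fractional bound of~\cite{DDMNS26} it gives $\ch(G)\le(Cr+o(1))\Delta/\log\Delta$ for $K_r$-free graphs, where $r$ is fixed and $C$ is absolute.
This is another route to the Alon--Krivelevich--Sudakov conjecture, first proved in~\cite{OAIb}.

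Davies, Jenssen, Perkins and Roberts~\cite{DJPR18} showed that the average size of an independent set in a triangle-free graph of maximum degree $\Delta$ already meets Shearer's bound asymptotically.
They conjectured that the maximum size exceeds the average by a factor of at least $4/3$.
By Theorem~\ref{thm:triangle}, any factor bounded away from one would improve Molloy's theorem.

In Appendix~\ref{app:edge} we recover Kahn's theorem~\cite{Kah00} that the list chromatic index of a multigraph is asymptotic to its fractional chromatic index.
Finally, the case $\theta=0$ of Theorem~\ref{thm:main} gives $\ch(G)\le\Delta^{1-1/300+o(1)}$ for bipartite graphs; compare the bound $0.797\Delta/\log\Delta$ of Bradshaw, Mohar and Stacho~\cite{BMS24}.
This case also shows that our theorems do not extend to correspondence coloring, where every $\Delta$-regular graph needs $\Omega(\Delta/\log\Delta)$ colors~\cite{Ber16}.

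The closest general transfer theorem we know is due to Yu and Zhang~\cite{YZ26}.
It stays within the first term of~\eqref{eq:chain}, passing from maximum degree to average degree in a hereditary class.

\subsection{Organization}

Section~\ref{sec:list} proves Theorems~\ref{thm:main} and~\ref{thm:hereditary}.
Section~\ref{sec:triangle} proves Theorem~\ref{thm:triangle} by passing from unweighted to weighted independent sets.

\section{List coloring}\label{sec:list}

\subsection{Proof overview}

We color the graph in many small steps, without asking that each step make progress everywhere.
Every vertex carries a \emph{load}, which records whether it is uncolored and how many colors its list has lost beyond a scheduled amount.
We control the loads through a potential defined as a maximum over auxiliary vertex weights, a device inspired by~\cite{MS25,Dav26}.

In each step we sample a sparse set $X$ of vertices and take the partial coloring of $X$ that is \emph{optimal} for the maximizing weights $w$.
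The fractional coloring is used only to construct competitors to this optimum.
Recoloring an arbitrary set $S$ at random shows that the optimum makes the expected progress on $S$, up to a cost at the boundary of $S$.
Such comparisons are familiar from the analysis of expansion moves~\cite{BVZ01}.

We then integrate over the level sets of $z/w$, where $z$ is any other weight function.
If this ratio varies slowly along edges, the boundary cost is negligible.
If it varies quickly, then $z$ was far from maximizing the potential, and its deficit pays for the boundary.
The second case needs the boundary cost to scale with the density of $X$, simultaneously for all $z$.
We arrange this with the local lemma, applied only to the choice of $X$.

\subsection{General proof structure}

Implicit constants in this section depend only on $K$.
We begin with three reductions.
First, replace every value $b(v)<1/\Delta$ by zero.
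This lowers each $b(U)$ by at most one, so the hypothesis survives with $(K+1)a$ in place of $a$.
Second, with this new $a$, set
\[
 \eps=(a\log\Delta/\Delta)^{1/150}.
\]
Since $\ch(G)\le\Delta+1$, we may assume that $\eps$ is sufficiently small in terms of $K$.
Then $\Delta$ is large, because $\eps\ge\Delta^{-1/150}$.
Third, add the functions $\sqrt\eps\,\one_{N(v)}$, $v\in V$, to $\cB$ and increase $K$ by one.
This preserves the hypothesis and raises $\|V\|$ by at most $\sqrt\eps\Delta$.
All nonzero values of members of $\cB$ are now at least $1/\Delta$, and our goal is
\begin{equation}\label{eq:goal}
 \ch(G)\le\theta\|V\|+O(\sqrt\eps\Delta).
\end{equation}
We use the parameters
\[
 \kappa=\frac1{\log\Delta},\qquad
 \eta=\eps^{17}\kappa,\qquad
 \beta=\eps-2\eps^2,\qquad
 \rho=\beta\eta,\qquad
 \mu=\frac1{\eps^6\Delta}.
\]
As $\Delta^{-1/5}\le\eps^{29}\Delta^{-1/150}\le\eps^{29}\kappa$ and $a/\Delta=\eps^{150}\kappa$, we have
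\begin{equation}\label{eq:small}
 \max\{\Delta^{-1/5},\,a/\Delta\}\le\eps^{12}\eta.
\end{equation}

For $\pi\in\RRnn^{\cB}$ write $B\pi=\Delta^{-1}\sum_b\pi_bb$, so that $(B\pi)(V)\le\|\pi\|_1$.
Our weights range over the compact convex set
\[
 \cW=\Bigl\{B\pi+\frac{\one_V}{\Delta|V|}:\ \pi\in\RRnn^{\cB},\ \|\pi\|_1=1\Bigr\}.
\]
Each $z\in\cW$ is positive and has $z(V)\le2$.
For a load $\ell\in\RRnn^V$, define
\[
 Q(z)=\frac1\Delta\sum_{u\in V}\sum_{v\in N(u)}z(u)^\kappa z(v)^{1-\kappa},\qquad
 \Phi_\ell(z)=\langle z,\ell\rangle+\eps Q(z),\qquad
 \Lambda(\ell)=\max_{z\in\cW}\Phi_\ell(z).
\]
The AM--GM inequality gives $0\le Q(z)\le z(V)\le2$ on $\cW$.
Taking $\pi$ to be a point mass gives
\begin{equation}\label{eq:pointwise}
 \langle b,\ell\rangle\le\Delta\Lambda(\ell)\qquad(b\in\cB).
\end{equation}
Thus a bound on the potential controls the load in every part of the graph.

Fix $\ell$ and a maximizer $w\in\cW$ of $\Phi_\ell$.
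For $z\in\RRnn^V$, write $h=z/w$ and set
\[
 \cD(z)=\frac1\Delta\sum_{u\in V}\sum_{v\in N(u)}
 w(u)^\kappa w(v)^{1-\kappa}\bigl(\sqrt{h(u)}-\sqrt{h(v)}\bigr)^2.
\]

\begin{lemma}\label{lem:deficit}
For every $z\in\cW$ we have $\Phi_\ell(z)\le\Lambda(\ell)-\eps\kappa\cD(z)$.
\end{lemma}

\begin{proof}
Since $\cW$ is convex and $\Phi_\ell$ is homogeneous of degree one,
\[
 \langle\nabla\Phi_\ell(w),z\rangle\le\langle\nabla\Phi_\ell(w),w\rangle=\Lambda(\ell).
\]
The left side exceeds $\Phi_\ell(z)$ by
\[
 \frac\eps\Delta\sum_{u}\sum_{v\in N(u)}w(u)^\kappa w(v)^{1-\kappa}
 \bigl(\kappa h(u)+(1-\kappa)h(v)-h(u)^\kappa h(v)^{1-\kappa}\bigr).
\]
Now apply the refined Young inequality $\kappa x+(1-\kappa)y-x^\kappa y^{1-\kappa}\ge\kappa(\sqrt x-\sqrt y)^2$ of~\cite{KM10}, which is a rearrangement of the AM--GM inequality $2\kappa\sqrt{xy}+(1-2\kappa)y\ge x^\kappa y^{1-\kappa}$.
\end{proof}

For $S\subseteq V$, let $N^S(u)$ consist of those $v\in N(u)$ for which exactly one of $u,v$ lies in $S$.
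The boundary cost at $u$ and its integral over level sets are
\[
 \partial_u(S)=\min\bigl\{w(u),\,\mu w(N^S(u))\bigr\},\qquad
 g_u(z)=\int_0^\infty\partial_u(\{v:h(v)>\lambda\})\,\mathrm d\lambda.
\]
We also write
\[
 s_u(z)=z(u)+\frac{z(N(u))}{\Delta}.
\]

\begin{lemma}\label{lem:boundary}
Each $g_u$ is homogeneous of degree one and satisfies $|g_u(z)-g_u(z')|\le\eps^{-6}s_u(|z-z'|)$ on $\RRnn^V$.
For $z\in\cW$,
\[
 \sum_{u\in V}g_u(z)\le6\eps^{-15}\cD(z)+6\eps^3.
\]
\end{lemma}

\begin{proof}
Homogeneity is a change of variable.
Changing $z(v)$ by $x$ alters the level set for $\lambda$ in an interval of length $|x|/w(v)$.
On that interval the integrand changes by at most $w(v)$ if $v=u$, by at most $\mu w(v)$ if $v\in N(u)$, and not at all otherwise.
This gives the Lipschitz bound.

Next, $\min\{x,y\}\le x^\kappa y^{1-\kappa}$, the function $y^{1-\kappa}$ is subadditive, and $\mu^{-\kappa}\le\Delta^\kappa<3$.
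Hence
\[
 \partial_u(S)\le3\mu\sum_{v\in N^S(u)}w(u)^\kappa w(v)^{1-\kappa},
 \qquad
 g_u(z)\le3\mu\sum_{v\in N(u)}w(u)^\kappa w(v)^{1-\kappa}|h(u)-h(v)|.
\]
For $x,y\ge0$ we have
\[
 |x-y|=(\sqrt x-\sqrt y)^2+2\sqrt{\min\{x,y\}}\,|\sqrt x-\sqrt y|
 \le2\eps^{-9}(\sqrt x-\sqrt y)^2+\eps^9x^\kappa y^{1-\kappa}.
\]
Summing gives $\sum_ug_u(z)\le3\eps^{-6}(2\eps^{-9}\cD(z)+\eps^9Q(z))$, and $Q(z)\le2$.
\end{proof}

The remaining ingredient is a sampling lemma.
We postpone its proof to Section~\ref{sub:sampling}.

\begin{lemma}\label{lem:sampling}
For $u\in V$, let $\tilde g_u:\RRnn^V\to\RRnn$ be homogeneous of degree one and satisfy $|\tilde g_u(z)-\tilde g_u(z')|\le s_u(|z-z'|)$.
Then every $R\subseteq V$ has a subset $X$ such that
\begin{enumerate}[(a)]
\item $|b(X)-\eta b(R)|\le\Delta^{2/3}$ for every $b\in\cB$, and
\item $\sum_{u\in X}\tilde g_u(z)\le2\eta\sum_{u\in V}\tilde g_u(z)+\Delta^{-1/5}$ for every $z\in\cW$.
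\end{enumerate}
\end{lemma}

\subsection{A single coloring step}\label{sub:step}

Let $X\subseteq R\subseteq V$, and suppose that $F$, $k$, $q$ and lists $(L(v))_{v\in R}$ satisfy
\begin{equation}\label{eq:step-hyp}
\begin{gathered}
 F\ge\max\{\chi_f(G[X]),\eps\eta\Delta\},\qquad
 k=\lceil(1+\eps)\eps F\rceil,\\
 q\ge\max\{k,\eps\Delta\},\qquad
 (1-\eps)q\le|L(v)|\le q\quad(v\in R).
\end{gathered}
\end{equation}
By a partial coloring we mean a proper $L$-coloring $\phi$ of a subset $Y_\phi$ of $X$.
Its \emph{excess} at $v\in R$ is
\[
 \xi_\phi(v)=\max\bigl\{0,\ |L(v)\cap\phi(N(v)\cap Y_\phi)|-k\bigr\},
\]
and $\xi_\phi=0$ outside $R$.
Set $\delta_\phi=\mu\xi_\phi-\one_{Y_\phi}$.

\begin{lemma}\label{lem:random}
There is a random partial coloring $\psi$ that always has zero excess, such that every $u\in X$ is colored with probability at least $\beta$ and receives any given color with probability at most $\mu$.
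\end{lemma}

\begin{proof}
Independently for each color $c$, activate $c$ with probability $\eps F/q$, and sample an independent set $I_c$ of $G[X]$ with all marginals $1/F$, independently of the activation.
Give $u\in X$ the first active color $c\in L(u)$ with $u\in I_c$, if there is one.
A given color is assigned to $u$ with probability at most $\eps/q\le1/\Delta\le\mu$.
Some color is assigned with probability at least $1-e^{-\eps(1-\eps)}\ge\eps-3\eps^2/2$.

Now uncolor all neighbors of every $v\in R$ whose list contains more than $k$ active colors.
This makes the excess zero.
The number of active colors in a list is binomial with mean at most $\eps F$, and $\eps^3F\ge\Delta^{4/5}$ by~\eqref{eq:small}.
By the Chernoff bound, a given vertex is uncolored in this way with probability at most $\Delta e^{-\eps^3F/3}\le\eps^2/2$.
\end{proof}

\begin{lemma}\label{lem:compare}
Let $\phi$ be a partial coloring minimizing $\langle w,\delta_\phi\rangle$.
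Then, for every $S\subseteq V$,
\[
 \sum_{v\in S}w(v)\delta_\phi(v)\le-\beta w(X\cap S)+2\sum_{u\in X}\partial_u(S).
\]
\end{lemma}

\begin{proof}
Let $X_0=\{u\in X:\partial_u(S)=w(u)\}$ and $X_1=X\setminus X_0$.
With $\psi$ from Lemma~\ref{lem:random}, construct $\phi'$ as follows.
Leave $X_0$ uncolored, use $\psi$ on $X_1\cap S$, and use $\phi$ on $X_1\setminus S$.
Then uncolor every vertex outside $S$ that shares its color with a neighbor in $S$.
The result is proper, and the expected weight uncolored in the last operation is at most
\[
 \sum_{u\in X_1\cap S}\mu w(N^S(u))\le\sum_{u\in X_1}\partial_u(S).
\]
Consequently
\[
 \EE w(Y_{\phi'})\ge w(Y_\phi\setminus S)+\beta w(X\cap S)-\sum_{u\in X}\partial_u(S).
\]
A neighbor across the boundary of $S$ removes at most one color from a list.
Since $\psi$ has zero excess, we have $\xi_{\phi'}(v)\le\one_{V\setminus S}(v)\xi_\phi(v)+|N^S(v)\cap X_1|$ for every $v$.
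Multiplying by $\mu w(v)$ and summing gives
\[
 \mu\langle w,\xi_{\phi'}\rangle\le\mu\sum_{v\notin S}w(v)\xi_\phi(v)+\sum_{u\in X_1}\partial_u(S).
\]
Substitute both estimates into $\langle w,\delta_\phi\rangle\le\EE\langle w,\delta_{\phi'}\rangle$ and cancel the terms outside $S$.
\end{proof}

\begin{proposition}\label{prop:step}
Let $X\subseteq R$ be given by Lemma~\ref{lem:sampling} for the functions $\tilde g_u=\eps^6g_u$, and assume~\eqref{eq:step-hyp}.
Then there is a partial coloring $\phi$ such that, for all $z\in\cW$,
\[
 \langle z,\delta_\phi\rangle\le-\rho z(R)+\tfrac12\eps\kappa\cD(z)+\eps\rho.
\]
\end{proposition}

\begin{proof}
Take $\phi$ from Lemma~\ref{lem:compare}.
Integrating its conclusion over the sets $\{v:h(v)>\lambda\}$ gives
\[
 \langle z,\delta_\phi\rangle\le-\beta z(X)+2\sum_{u\in X}g_u(z).
\]
Part (a) of Lemma~\ref{lem:sampling} gives $z(X)\ge\eta z(R)-2\Delta^{-1/3}$.
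Part (b), Lemma~\ref{lem:boundary} and~\eqref{eq:small} give
\[
 2\sum_{u\in X}g_u(z)\le4\eta\sum_{u\in V}g_u(z)+2\eps^{-6}\Delta^{-1/5}
 \le24\eps^2\kappa\cD(z)+O(\eps^3\eta).
\]
The result follows because $\Delta^{-1/3}\le\eps^3\eta$, $\eps\rho\ge\eps^2\eta/2$, and $\eps$ is small.
\end{proof}

\subsection{The coloring induction}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first fix a schedule.
Let $m=\|V\|/\Delta\le1$ and $\gamma_t=(1-\rho)^t$, and let $T$ be the least integer with $\gamma_T\le\eps$.
Then $\gamma_t\ge\eps/2$ for $t\le T$, and $T=O(\log(1/\eps)/(\eps\eta))$.
Set
\[
 F_t=\theta\eta\Delta(\gamma_tm+3\eps)+\eps\eta\Delta,\qquad
 k_t=\lceil(1+\eps)\eps F_t\rceil,\qquad
 q_t=\lceil5\sqrt\eps\Delta\rceil+\sum_{j=t}^{T-1}k_j.
\]
Since $\sum_t\gamma_t\le1/\rho$,
\[
 q_0\le\frac{1+\eps}{1-2\eps}\,\theta\|V\|+O(T\eps^2\eta\Delta+\sqrt\eps\Delta)
 =\theta\|V\|+O(\sqrt\eps\Delta).
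\]
To prove~\eqref{eq:goal}, it therefore suffices to color $G$ from arbitrary lists of size $q_0$.

At time $t$ we have a set $R_t$ of uncolored vertices, a proper list coloring of $V\setminus R_t$, and an accumulated excess $\bar\xi_t:V\to\mathbb Z_{\ge0}$.
Define
\[
 \ell_t=\one_{R_t}+\mu\gamma_t\bar\xi_t,\qquad
 J_t=\{v:\bar\xi_t(v)>\eps^2\Delta\}.
\]
We maintain the following properties.
\begin{enumerate}[(i)]
\item $\Lambda(\ell_t)\le\gamma_tm+3\eps$.
\item $R_t\cap J_t=\emptyset$, and each $v\in R_t$ has a sublist $L_t(v)$ of exactly $q_t-\bar\xi_t(v)-|N(v)\cap J_t|$ colors, none of which is used on $N(v)$.
\end{enumerate}
They hold for $R_0=V$ and $\bar\xi_0=0$, as $\Lambda(\one_V)\le m+1/\Delta+2\eps$.
Note that $\ell_t\ge\eps^{-3}/2$ on $J_t$.
Thus (i) and~\eqref{eq:pointwise}, applied to $b=\sqrt\eps\,\one_{N(v)}$, imply
\begin{equation}\label{eq:junk}
 |N(v)\cap J_t|\le4\eps^{5/2}\Delta\le\eps^2\Delta\qquad(v\in V).
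\end{equation}
Together with (ii), this gives $|L_t(v)|\ge q_t-2\eps^2\Delta\ge(1-\eps)q_t$ for $v\in R_t$.

Suppose that (i) and (ii) hold for some $t<T$.
Let $w$ maximize $\Phi_{\ell_t}$, and take $X\subseteq R_t$ as in Proposition~\ref{prop:step}.
By~\eqref{eq:pointwise} we have $\|R_t\|\le\Delta(\gamma_tm+3\eps)$.
The hypothesis of the theorem, Lemma~\ref{lem:sampling}(a) and~\eqref{eq:small} now give
\[
 \chi_f(G[X])\le\theta\bigl(\eta\|R_t\|+\Delta^{2/3}\bigr)+a\le F_t.
\]
Hence~\eqref{eq:step-hyp} holds for $F_t,k_t,q_t,L_t$.
Extend the coloring by the partial coloring $\phi$ of Proposition~\ref{prop:step}, and set
\[
 \bar\xi_{t+1}=\bar\xi_t+\xi_\phi,\qquad
 R_{t+1}=R_t\setminus(Y_\phi\cup J_{t+1}).
\]
Then $\ell_{t+1}\le(1-\rho)\ell_t+\rho\one_{R_t}+\delta_\phi$.
For $z\in\cW$, Proposition~\ref{prop:step} and then Lemma~\ref{lem:deficit} give
\begin{align*}
 \Phi_{\ell_{t+1}}(z)
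 &\le(1-\rho)\Phi_{\ell_t}(z)+\eps\rho Q(z)+\tfrac12\eps\kappa\cD(z)+\eps\rho\\
 &\le(1-\rho)\Lambda(\ell_t)+3\eps\rho.
\end{align*}
This proves (i), and therefore~\eqref{eq:junk}, at time $t+1$.

We complete the step by coloring the uncolored vertices of $J_{t+1}$ greedily.
Such a vertex $v$ lies in $R_t$, so $|L_t(v)|\ge4\sqrt\eps\Delta$.
It loses at most $|N(v)\cap X|\le\eta\Delta+\Delta^{2/3}/\sqrt\eps\le\eps^2\Delta$ colors to $\phi$, and at most $\eps^2\Delta$ to its neighbors in $J_{t+1}$.
A color therefore remains.
During the whole step, a vertex $v\in R_{t+1}$ loses at most $k_t+\xi_\phi(v)+|N(v)\cap(J_{t+1}\setminus J_t)|$ colors of $L_t(v)$.
Trimming the lists gives (ii) at time $t+1$.

At time $T$ we have $\Lambda(\ell_T)\le4\eps$, so $G[R_T]$ has maximum degree at most $4\sqrt\eps\Delta$ by~\eqref{eq:pointwise}.
Its lists have size at least $5\sqrt\eps\Delta-2\eps^2\Delta>4\sqrt\eps\Delta$, and we finish greedily.
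\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hereditary}]
Let $D=\Delta/(\log\Delta)^{300p+2}$, so that $\log D\sim\log\Delta$.
There is $\theta=(A+o(1))/(\log\Delta)^p$ such that every $H\in\cG$ satisfies $\chi_f(H)\le\theta\max\{\Delta(H),D\}$.
For large $\Delta$, apply Theorem~\ref{thm:main} with $\cB=\{\one_{N(v)}:v\in V\}$, $K=A+1$ and $a=KD$.
The error term is $O(\Delta/(\log\Delta)^{p+1/300})$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:sampling}}\label{sub:sampling}

We first control a discrete family of sparse weights by applying the local lemma to connected sets, in the manner of Bilu and Linial~\cite{BL06}.
We then approximate an arbitrary weight, one scale at a time, by a random member of this family.
This is a form of Maurey's empirical method~\cite{Pis81}.

\begin{proof}[Proof of Lemma~\ref{lem:sampling}]
Let $\omega(s)=\max\{0,1-|\log_2s|\}$, with $\omega(0)=0$.
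This function is $3$-Lipschitz and vanishes outside $(1/2,2)$.
Define $H_u(z)=\tilde g_u(z)\omega(s_u(z))$, which depends only on the values of $z$ on $N[u]$.
Since $\tilde g_u(z)\le s_u(z)$, we have
\begin{equation}\label{eq:H}
 0\le H_u\le2,\qquad
 |H_u(z)-H_u(z')|\le7s_u(|z-z'|),\qquad
 \tilde g_u(z)=\sum_\lambda\lambda H_u(z/\lambda).
\end{equation}
Here and below, $\lambda$ runs over the integer powers of two.
For the middle inequality, note that both terms vanish unless one argument, say $z$, has $s_u(z)<2$, and then $\tilde g_u(z)<2$.
Given $X$, set
\[
 \Psi(z)=\sum_{u\in X}H_u(z)-2\eta\sum_{u\in V}H_u(z).
\]

\smallskip\noindent\emph{Sparse weights.}
For $y\in\mathbb Z_{\ge0}^{\cB}$ let $z_y=\sqrt\Delta\,By$.
We claim that, for a constant $C_2$, there is $X\subseteq R$ satisfying (a) and
\begin{equation}\label{eq:net}
 \Psi(z_y)\le C_2\|y\|_1\log\Delta\qquad\text{for all }y.
\end{equation}
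Join two members of $\cB$ if both of their supports meet some closed neighborhood $N[u]$.
This defines a graph on $\cB$ of maximum degree $\Delta^{O(1)}$.
Both sides of~\eqref{eq:net} are additive over the components of the support of $y$, so we need only consider nonzero $y$ with connected support.

Put each vertex of $R$ in $X$ independently with probability $\eta$.
As $e^x-1\le2x$ on $[0,1]$, we have $\EE e^{\Psi(z_y)/2}\le1$.
Thus, if $\|y\|_1=j$, then~\eqref{eq:net} fails for $y$ with probability at most $\Delta^{-C_2j/2}$.
Call this a bad event of size $j$.
By Hoeffding's inequality, (a) fails for a given $b$ with probability at most $2\exp(-2\Delta^{1/3})\le\Delta^{-C_2/2}$.
Call this a bad event of size one.

A bad event of size $j$ depends on the choices at no more than $2j\Delta^2$ vertices.
A connected set of at most $j$ members of $\cB$ can be traversed by a walk of length at most $2j$, and it supports at most $2^j$ vectors $y$ with $\|y\|_1=j$.
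Hence each vertex is involved in at most $\Delta^{C_1j}$ bad events of size $j$, for a constant $C_1$.
Take $C_2=2C_1+8$, and assign the number $x_j=\Delta^{-(C_1+3)j}$ to each event of size $j$.
The numbers assigned to all events sharing a vertex with it sum to at most $4j/\Delta$.
Its probability is at most $x_j\Delta^{-j}\le x_je^{-8j/\Delta}$, so the asymmetric local lemma applies.
(Only finitely many bad events are nonempty, since $\Psi\le2|V|$.)
This proves the claim, and we fix such an $X$.

\smallskip\noindent\emph{One scale.}
We next show that
\begin{equation}\label{eq:one-scale}
 \Psi(B\nu)\le O(\Delta^{-1/4})\|\nu\|_1\qquad(\nu\in\RRnn^{\cB}).
\end{equation}
Let the $y_b$ be independent Poisson variables with means $\nu_b/\sqrt\Delta$, and write $x=B\nu=\EE z_y$.
Fix $u$ and set $s=s_u(x)$.
Since $z_y=\Delta^{-1/2}\sum_by_bb$, with $b(v)\le1$ and $s_u(b)\le2$,
\[
 \operatorname{Var}z_y(v)\le x(v)/\sqrt\Delta,\qquad
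 \operatorname{Var}s_u(z_y)\le2s/\sqrt\Delta.
\]
If $s\ge1/4$, then~\eqref{eq:H} and Cauchy--Schwarz give
\[
 \EE|H_u(z_y)-H_u(x)|\le7\Delta^{-1/4}s_u(\sqrt x)\le7\Delta^{-1/4}\sqrt{2s}\le20\Delta^{-1/4}s.
\]
If $s<1/4$, then $H_u(x)=0$, and Chebyshev's inequality gives
\[
 \EE H_u(z_y)\le2\PP(s_u(z_y)>1/2)\le64s/\sqrt\Delta.
\]
As $\sum_us_u(x)\le2\|\nu\|_1$, it follows that $\Psi(x)\le\EE\Psi(z_y)+O(\Delta^{-1/4})\|\nu\|_1$.
By~\eqref{eq:net} we have $\EE\Psi(z_y)\le C_2\|\nu\|_1\log\Delta/\sqrt\Delta$, which proves~\eqref{eq:one-scale}.

\smallskip\noindent\emph{All scales.}
Let $z=B\pi$ with $\|\pi\|_1=1$.
For each $\lambda$, define the truncation
\[
 \nu^\lambda_b=
 \begin{cases}
  0,&\pi_b/\lambda<\Delta^{-K},\\
  \min\{\pi_b/\lambda,\,2\Delta^3\},&\text{otherwise}.
 \end{cases}
\]
For each $b$ there are $O(\log\Delta)$ scales with $\Delta^{-K}\le\pi_b/\lambda<2\Delta^3$, and the smaller scales contribute at most $2\pi_b$ to $\sum_\lambda\lambda\nu^\lambda_b$.
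Hence $\sum_\lambda\lambda\|\nu^\lambda\|_1=O(\log\Delta)$.

We compare $H_u(z/\lambda)$ with $H_u(B\nu^\lambda)$.
Suppose first that some $b$ whose support meets $N[u]$ has $\pi_b/\lambda\ge2\Delta^3$.
Its nonzero values are at least $1/\Delta$, so $s_u(z/\lambda)\ge s_u(B\nu^\lambda)\ge2$ and both quantities vanish.
Otherwise $0\le z/\lambda-B\nu^\lambda\le1/\Delta$ on $N[u]$, because each vertex lies in at most $\Delta^K$ supports.
In this case the two quantities differ by at most $14/\Delta$, and both vanish unless $\lambda<2s_u(z)$.
Therefore
\[
 \sum_u\sum_\lambda\lambda\,|H_u(z/\lambda)-H_u(B\nu^\lambda)|\le\frac{56}{\Delta}\sum_us_u(z)=O(1/\Delta).
\]
Combining this with~\eqref{eq:H} and~\eqref{eq:one-scale} gives
\[
 \sum_{u\in X}\tilde g_u(z)-2\eta\sum_{u\in V}\tilde g_u(z)
 =\sum_\lambda\lambda\Psi(z/\lambda)\le O(\Delta^{-1/4}\log\Delta).
\]
Adding $\one_V/(\Delta|V|)$ to $z$ changes the left side by at most $2/\Delta$.
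Since $\Delta$ is large, (b) follows.
\end{proof}

\section{Triangle-free graphs}\label{sec:triangle}

\subsection{Proof overview}

By Theorem~\ref{thm:hereditary}, it is enough to prove the bound in Theorem~\ref{thm:triangle} for $\chi_f$.
By linear programming duality, this means finding a heavy independent set for every positive weight function $x$.
We use the following theorem of Martinsson and Steiner~\cite[Thm.~2.1]{MS25}, which is also the triangle-free case of~\cite[Thm.~2]{Dav26}.
Here $f(d)=(d\log d-d+1)/(d-1)^2$ is Shearer's function, extended continuously to $[0,\infty)$.
It is decreasing and convex, and $f(d)\sim\log d/d$ as $d\to\infty$.

\begin{theorem}[Martinsson--Steiner]\label{thm:MS}
For every triangle-free graph with positive vertex weights $w$, some random independent set contains each vertex $v$ with probability at least $f(w(N(v))/w(v))$.
\end{theorem}

If $x$ varies appreciably along edges, the choice $w=\sqrt x$ already gains a constant factor.
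Otherwise we split the vertices into levels of almost constant weight, with few edges between levels, and apply the unweighted hypothesis to each level in turn.
Triangle-freeness lets us combine the resulting independent sets with little loss.

\subsection{From unweighted to weighted independent sets}

Assume the hypothesis of Theorem~\ref{thm:triangle} and write $c=1+\zeta$.
We first put the hypothesis in a linear form.
This is a variant of the graph case of the theorem of Yu and Zhang~\cite{YZ26}.

\begin{lemma}\label{lem:linear}
For all sufficiently large $D$ and every $H\in\cG$,
\[
 \alpha(H)\ge\frac{2c\log D}{D^2}\bigl(D|V(H)|-|E(H)|\bigr).
\]
\end{lemma}

\begin{proof}
Repeatedly delete a vertex of maximum degree, and let $d_v$ be the degree of $v$ when it is deleted.
The $n(t)$ vertices with $d_v\le t$ induce a graph of maximum degree at most $t$.
Hence $n(t)\le(t+1)\alpha(H)$ for all $t$, and $n(t)\le(1-\zeta+o(1))\alpha(H)t/\log t$ as $t\to\infty$, uniformly in $H$.
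It follows that
\[
 D|V(H)|-|E(H)|=\sum_v(D-d_v)\le\int_0^Dn(t)\,\mathrm dt
 \le(1-\zeta+o(1))\frac{\alpha(H)D^2}{2\log D}.
\]
This suffices because $c(1-\zeta)<1$.
\end{proof}

\begin{lemma}\label{lem:levels}
Fix $0<\tau\le1/64$ and let $\Delta$ be sufficiently large.
Let $G=(V,E)\in\cG$ have maximum degree at most $\Delta$, and let the positive weights $x$ satisfy
\[
 \sum_{uv\in E}\bigl(\sqrt{x(u)}-\sqrt{x(v)}\bigr)^2\le\tau^{10}\Delta x(V).
\]
Then $G$ has an independent set $I$ with $x(I)\ge c(1-8\tau)x(V)\log\Delta/\Delta$.
\end{lemma}

\begin{proof}
Assign to $v$ the level $j(v)=\lfloor\tau^{-1}\log x(v)+U\rfloor$, where $U$ is uniform on $[0,1]$.
If $x(u)\ge x(v)$, then
\[
 x(v)\,\EE|j(u)-j(v)|=\frac{x(v)}\tau\log\frac{x(u)}{x(v)}
 \le\frac2\tau\sqrt{x(v)}\bigl(\sqrt{x(u)}-\sqrt{x(v)}\bigr).
\]
Summing over edges and using Cauchy--Schwarz, we can fix $U$ so that $\sum_ur(u)\le2\tau^4\Delta x(V)$, where
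\[
 r(u)=\sum_{\substack{v\in N(u)\\ j(v)<j(u)}}x(v)\bigl(j(u)-j(v)\bigr).
\]
Discard every vertex with $r(u)>\tau^3\Delta x(u)$.
The discarded weight is at most $2\tau x(V)$.

We build a random independent set $I$, starting from $\emptyset$ and treating the levels in decreasing order.
Let $p=\Delta^{-\tau}$.
On reaching level $j$, define for each of its remaining vertices
\[
 y(v)=\sum_{u\in I\cap N(v)}\bigl(j(u)-j\bigr),
\]
and let $V_j$ be the set of those with $\tau^{y(v)}\ge p$.
Then do the following.
\begin{itemize}
\item Delete each $u\in I$ independently with probability $\tau^{j(u)-j}$.
\item Among the vertices $v\in V_j$ with no neighbor left in $I$, retain each independently with probability $p\tau^{-y(v)}$.
\item Add to $I$ a maximum independent set of the graph $H_j$ induced by the retained vertices.
\end{itemize}
Condition on the history before level $j$.
Each vertex of $V_j$ is retained with probability exactly $p$.
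Adjacent vertices have no common neighbor, so they are retained independently.
Thus $\EE|V(H_j)|=p|V_j|$ and $\EE|E(H_j)|\le p^2\Delta|V_j|/2$.
Lemma~\ref{lem:linear} with $D=p\Delta$ gives $\EE\alpha(H_j)\ge c(1-\tau)|V_j|\log\Delta/\Delta$.
Weights within a level differ by a factor of at most $e^\tau$, so the expected weight added is at least $c(1-2\tau)x(V_j)\log\Delta/\Delta$.

Let $I^*$ be the set of all vertices ever added.
Over the vertices that were not discarded,
\[
 \sum_vx(v)y(v)\le\sum_{u\in I^*}r(u)\le\tau^3\Delta x(I^*).
\]
Those outside $\bigcup_jV_j$ have $y(v)>\tau\log\Delta/\log(1/\tau)\ge\tau^2\log\Delta$, so their total weight is at most $\tau\Delta x(I^*)/\log\Delta$.
Summing over levels yields
\[
 \EE x(I^*)\ge c(1-2\tau)\Bigl((1-2\tau)x(V)\frac{\log\Delta}{\Delta}-\tau\EE x(I^*)\Bigr).
\]
Since $c\le2$, this implies $\EE x(I^*)\ge c(1-6\tau)x(V)\log\Delta/\Delta$.
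Once added, a vertex is later deleted with probability at most $\sum_{i\ge1}\tau^i\le2\tau$.
The final set therefore has $\EE x(I)\ge(1-2\tau)\EE x(I^*)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:triangle}]
Set $\tau=\zeta/32$ and let $x$ be any positive weight function on $G$.
Write
\[
 \bar d=\frac2{x(V)}\sum_{uv\in E}\sqrt{x(u)x(v)}.
\]
If $\bar d\le(1-\tau^{10})\Delta$, apply Theorem~\ref{thm:MS} with $w=\sqrt x$.
The $x$-weighted average of $w(N(v))/w(v)$ is $\bar d$, so Jensen's inequality gives an independent set of weight at least $x(V)f((1-\tau^{10})\Delta)$.
Otherwise
\[
 \sum_{uv\in E}\bigl(\sqrt{x(u)}-\sqrt{x(v)}\bigr)^2\le(\Delta-\bar d)x(V)\le\tau^{10}\Delta x(V),
\]
and Lemma~\ref{lem:levels} applies, with $c(1-8\tau)\ge1+\zeta/2\ge1/(1-\tau^{10})$.
As $x$ was arbitrary, $\chi_f(G)\le(1-\tau^{10}+o(1))\Delta/\log\Delta$.
Theorem~\ref{thm:hereditary} completes the proof.
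\end{proof}

\section{Tool and computational resource disclosure}

This paper was written by an AI model.
The proofs use no computer calculations and have not been formally verified.

\appendix
\section{List edge colorings of multigraphs}\label{app:edge}

Let $H$ be a loopless multigraph of maximum degree $D$, and let $G$ be its line graph.
For $U\subseteq E(H)$, write $D_U$ for the maximum degree of $(V(H),U)$.
Edmonds's theorem~\cite{Edm65} states that $\chi_f(G[U])$ is the maximum of $D_U$ and the ratios
\[
 \frac{2|U\cap E(H[W])|}{|W|-1},
\]
over sets $W$ of odd size at least three.
It is enough to consider $W$ for which $H[W]$ is connected.

Fix an integer $k\ge3$.
Let $\cB$ contain $(1+1/k)/2$ times the indicator of the edges at each vertex of $H$, and $1/(|W|-1)$ times the indicator of $E(H[W])$ for each such $W$ with $|W|\le k$.
This family is $(kD,k+1)$-local.
The ratio for a set with $|W|>k$ is at most $(1+1/k)D_U$, so $\chi_f(G[U])\le2\|U\|$ for every $U$.
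Moreover, $2\|E(H)\|\le(1+1/k)\chi_f(G)$.
Theorem~\ref{thm:main} with $\theta=2$ and $a=1$ gives
\[
 \ch(G)\le(1+1/k)\chi_f(G)+o(D)\qquad\text{as }D\to\infty.
\]
Since $\chi_f(G)\ge D$ and $k$ is arbitrary, $\ch(G)=(1+o(1))\chi_f(G)$, which is the theorem of Kahn~\cite{Kah00}.

\begin{thebibliography}{99}

\bibitem{AKS80} M.~Ajtai, J.~Koml\'os and E.~Szemer\'edi, A note on Ramsey numbers, \emph{J. Combin. Theory Ser. A} 29 (1980), 354--360.

\bibitem{Ber16} A.~Bernshteyn, The asymptotic behavior of the correspondence chromatic number, \emph{Discrete Math.} 339 (2016), 2680--2692.

\bibitem{BL06} Y.~Bilu and N.~Linial, Lifts, discrepancy and nearly optimal spectral gap, \emph{Combinatorica} 26 (2006), 495--519.

\bibitem{Bol81} B.~Bollob\'as, The independence ratio of regular graphs, \emph{Proc. Amer. Math. Soc.} 83 (1981), 433--436.

\bibitem{BVZ01} Y.~Boykov, O.~Veksler and R.~Zabih, Fast approximate energy minimization via graph cuts, \emph{IEEE Trans. Pattern Anal. Mach. Intell.} 23 (2001), 1222--1239.

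\bibitem{BMS24} P.~Bradshaw, B.~Mohar and L.~Stacho, Bipartite graphs are $(\frac45-\eps)\frac{\Delta}{\log\Delta}$-choosable, preprint, 2024.

\bibitem{Dav26} E.~Davies, Random independent sets and local sparsity, arXiv:2609.04654, 2026.

\bibitem{DDMNS26} E.~Davies, A.~Dhawan, A.~Methuku, H.~Nguyen and J.~Seo, Fractional colorings of $K_r$-free graphs with local demands, arXiv:2611.04297, 2026.

\bibitem{DJPR18} E.~Davies, M.~Jenssen, W.~Perkins and B.~Roberts, On the average size of independent sets in triangle-free graphs, \emph{Proc. Amer. Math. Soc.} 146 (2018), 111--124.

\bibitem{DKPS20} E.~Davies, R.~J.~Kang, F.~Pirot and J.-S.~Sereni, Graph structure via local occupancy, arXiv:2003.14361, 2020.

\bibitem{Edm65} J.~Edmonds, Maximum matching and a polyhedron with $0,1$-vertices, \emph{J. Res. Nat. Bur. Standards} 69B (1965), 125--130.

\bibitem{Joh96} A.~Johansson, Asymptotic choice number for triangle free graphs, DIMACS technical report, 1996.

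\bibitem{Kah00} J.~Kahn, Asymptotics of the list-chromatic index for multigraphs, \emph{Random Structures Algorithms} 17 (2000), 117--156.

\bibitem{KM10} F.~Kittaneh and Y.~Manasrah, Improved Young and Heinz inequalities for matrices, \emph{J. Math. Anal. Appl.} 361 (2010), 262--269.

\bibitem{MS25} A.~Martinsson and R.~Steiner, Random independent sets in triangle-free graphs, \emph{Forum Math. Sigma} 13 (2025).

\bibitem{Mol19} M.~Molloy, The list chromatic number of graphs with small clique number, \emph{J. Combin. Theory Ser. B} 134 (2019), 264--284.

\bibitem{OAIa} OpenAI, A logarithmic independence bound for clique-free graphs, preprint, github.com/openai/math, 2026.

\bibitem{OAIb} OpenAI, Correspondence coloring graphs with a forbidden clique, preprint, github.com/openai/math, 2026.

\bibitem{Pis81} G.~Pisier, Remarques sur un r\'esultat non publi\'e de B.~Maurey, \emph{S\'eminaire d'Analyse Fonctionnelle} 1980--1981, Exp.~5, \'Ecole Polytechnique.

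\bibitem{Rod85} V.~R\"odl, On a packing and covering problem, \emph{European J. Combin.} 6 (1985), 69--78.

\bibitem{She83} J.~B.~Shearer, A note on the independence number of triangle-free graphs, \emph{Discrete Math.} 46 (1983), 83--87.

\bibitem{YZ26} J.~Yu and J.~Zhang, Hypergraph independence bounds: from maximum degree to average degree, arXiv:2604.28046, 2026.

\end{thebibliography}

\end{document}
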